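\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label={\rm(\alph*)},itemsep=2pt}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
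\newcommand{\wh}{\widehat}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Law}{Law}

\begin{document}

\title[The Bernoulli property of random surfaces]{The Bernoulli property of integer-valued random surfaces with convex interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every delocalized minimal phase of an integer-valued random surface with convex finite-range pair interactions is isomorphic to a Bernoulli shift, in every dimension $d\ge2$ and at every interior slope. A localized minimal phase is a factor of an i.i.d.\ field together with a circle rotation, and it is Bernoulli exactly when its slope is an integer vector. The results apply to the solid-on-solid and discrete Gaussian models, the six-vertex model with $a,b\le c$, and proper $3$-colorings of $\Z^d$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
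\tableofcontents

\section{Introduction}

An integer-valued \emph{random surface} is a random function $\phi:\Z^d\to\Z$ whose energy is a sum of convex functions of its increments. The solid-on-solid and discrete Gaussian models of crystal interfaces are of this form. So are square ice, a large part of the six-vertex model, and uniform proper $3$-colorings, once they are written in terms of their height functions.

The general theory of these models is due to Sheffield \cite{She}. Its basic objects are the \emph{minimal phases}, the ergodic laws of the increments that minimize the free energy at a given slope. A phase is \emph{localized} if the fluctuations of the surface around a plane are tight, and \emph{delocalized} otherwise. In two dimensions delocalization is the typical behavior. It occurs for every nearest-neighbor model at every non-integer interior slope \cite{She}, and for the solid-on-solid and discrete Gaussian models also at slope zero when the temperature is high \cite{FrS}.

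A stationary random field is \emph{Bernoulli} if it is isomorphic to an i.i.d.\ field or, equivalently, if it can be produced from i.i.d.\ noise by a rule that commutes with shifts. Ornstein and Weiss proved that the plus state of the Ising model is Bernoulli; see \cite{Ada}. Tail triviality is not enough for this property, even among Markov random fields \cite{Hof}. General criteria for the Bernoulli property of equilibrium measures are the subject of recent work of Austin \cite{Aus}.

The closest earlier result for height functions is the theorem of Ray and Spinka \cite{RS} that the measure of maximal entropy for proper $3$-colorings of $\Z^2$ is Bernoulli. This is the zero-slope phase of square ice, which is delocalized \cite{CPST}. Their proof uses the Russo--Seymour--Welsh estimates of \cite{DHLRR} and the FKG inequality for the absolute value of the height, and these tools are tied to two dimensions and zero slope. They point out that in sufficiently high dimension the Bernoulli property holds up to a period, as a consequence of the long-range order proved in \cite{FeS}. Other results concern strongly localized regimes. These include finitary codings for the six-vertex model with large $c$ \cite{RS2} and the description by Adhikari, Gheissari and Peled \cite{AGP} of certain sloped low-temperature phases in $d\ge3$. We know of no earlier proof of the Bernoulli property for sloped square ice, for the delocalized solid-on-solid or discrete Gaussian models, or, up to a period, for $3$-colorings of $\Z^3$.

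This paper decides the question for all minimal phases. A delocalized phase is always Bernoulli, and it remains so when the heights modulo any integer are recorded. A localized phase has a height offset, a point of the circle that the shifts rotate by the slope. We show that this rotation is the only obstruction. In particular, every weakly mixing minimal phase is Bernoulli, and so is every minimal phase of a nearest-neighbor model on $\Z^2$.

The proof compares two copies of the surface by Sheffield's \emph{cluster swapping} \cite[Chapter 8]{She}; see also \cite{CP,CPST}. We first show that the relevant swappable clusters are finite. For nearest-neighbor interactions, statements of this kind underlie Sheffield's uniqueness and extremality theorems. We follow his plan of swapping infinite clusters and then applying the variational principle and the Burton--Keane theorem \cite{BK}, and we give a full proof in the form and generality needed here. In a localized phase the two copies have a common reference height, and one finishes as in disagreement percolation \cite{vdB}. In a delocalized phase there is no such height. Clusters at different levels overlap, and swapping one of them destroys others. The main new step is a reversible dynamics that swaps large clusters at rates for which a universal second moment bound holds. It improves any block coupling of the two copies by a definite amount, and this replaces crossing estimates.

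The argument gives no rate of mixing, whereas \cite{RS} obtains a power law in its setting. We also make no claim that the factor maps are finitary.

\subsection{Outline}
Section \ref{sec:set} defines the models and collects the tools that we use. The results are stated in Section \ref{sec:main}. Section \ref{sec:clusters} rules out infinite clusters. Section \ref{sec:FI} constructs the couplings and proves the main results. Appendix \ref{app:tech} contains two technical lemmas, and Appendix \ref{app:code} builds the factor map.

\subsection{Notation and conventions}
We write $\Lambda_n=[-n,n]^d\cap\Z^d$ and $\Z_+=\{0,1,2,\dots\}$. The words \emph{stationary}, \emph{invariant}, \emph{ergodic} and \emph{equivariant} refer to the shifts $T_z$, $z\in\Z^d$. Shannon entropy is $H$, relative entropy is $\cH(\,\cdot\,\|\,\cdot\,)$, and entropy per site is $\ent$. \emph{Mass transport} means the identity $\E\sum_yF(0,y)=\E\sum_xF(x,0)$ for a random $F\ge0$ whose law is invariant under diagonal shifts.

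\section{Setting and past results}\label{sec:set}

\subsection{Height functions}
Fix $d\ge2$ and a finite set $\cR\subset\Z^d$ that contains $e_1,\dots,e_d$ and is disjoint from $-\cR$. Let $r=\max_{v\in\cR}|v|_\infty$. The \emph{edge based at $x$} of type $v\in\cR$ is $e=(x,x+v)$, and $\nabla_e\phi=\phi(x+v)-\phi(x)$. Paths may use edges in either direction. An edge is \emph{inside} a set if both endpoints are in it, and \emph{meets} the set if at least one is. Objects indexed by $v$ are also indexed by the edges of type $v$.

For each $v\in\cR$ let $V_v:\Z\to(-\infty,\infty]$ be convex, not identically infinite, and such that $V_v(k)\to\infty$ as $|k|\to\infty$. Then $V_v$ grows at least linearly. Adding a constant to $V_v$ does not change the model, and we take $\pi_v=e^{-V_v}$ to be a probability measure on $\Z$. Let $a_v\ge-\infty$ and $b_v\le\infty$ be the endpoints of the interval $\{V_v<\infty\}$. The set of \emph{interior slopes} is
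\[
\cU=\{u\in\R^d: a_v<u\cdot v<b_v\text{ for all }v\in\cR\}.
\]

A \emph{height function} is a map $\phi:\Z^d\to\Z$ with $\pi_e(\nabla_e\phi)>0$ for all $e$. Shifts act by $T_z\phi=\phi(\,\cdot+z)$. For $q\ge1$, $\Omega_q$ is the space of height functions modulo additive constants in $q\Z$, and $\Omega=\Omega_1$ is the space of gradient configurations. A stationary law $\mu$ on $\Omega$ lifts to a stationary law $\mu_q$ on $\Omega_q$, under which $\phi(0)\bmod q$ is uniform and independent of the increments.

For finite $\Lambda$, let $\gamma_\Lambda(\,\cdot\,|\,\phi)$ be the law on height functions $\psi$ that equal $\phi$ off $\Lambda$, with weights proportional to $\prod_{e\text{ meets }\Lambda}\pi_e(\nabla_e\psi)$. A law that is preserved by all these kernels is \emph{Gibbs}.

\begin{example}\label{ex:models}
In the following list $V_v=\infty$ wherever it is not specified, and additive constants are ignored.
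\begin{enumerate}
\item Let $\cR=\{e_1,\dots,e_d\}$ and $\beta>0$. The \emph{solid-on-solid} and \emph{discrete Gaussian} models have $V_v(k)=\beta|k|$ and $V_v(k)=\beta k^2$. \emph{Uniform $K$-Lipschitz functions} have $V_v=0$ on $[-K,K]$. \emph{Square ice} has $d=2$ and $V_v=0$ on $\{0,1\}$.
\item The \emph{six-vertex model} with weights $0<a,b\le c$ has $d=2$, $\cR=\{e_1,e_2,e_1\pm e_2\}$, $V_{e_i}=0$ on $\{0,1\}$, and
\[
V_{e_1+e_2}(1+k)=|k|\log(c/a),\qquad V_{e_1-e_2}(k)=|k|\log(c/b)\qquad\text{for }|k|\le1.
\]
\item Let $\cR=\{e_1,\dots,e_d\}$ and $V_v=0$ on $\{1,2\}$. Reduction modulo $3$ is an equivariant bijection from $\Omega_3$ onto the \emph{proper $3$-colorings} of $\Z^d$. Indeed, if the increments of a coloring are represented in $\{1,2\}$, their signed sum around a unit square lies in $[-2,2]\cap3\Z=\{0\}$.
\end{enumerate}
\end{example}

\subsection{Free energy and minimal phases}
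The \emph{free energy} of a stationary law $\mu$ on $\Omega$ is the specific relative entropy
\begin{equation}\label{eq:f}
f(\mu)=\lim_{n\to\infty}|\Lambda_n|^{-1}\,\cH\Bigl(\Law_\mu(\nabla_e\phi: e\text{ based in }\Lambda_n)\,\Big\|\,\textstyle\bigotimes_e\pi_e\Bigr).
\end{equation}
The limit exists and equals the supremum over $n$, and $f$ is affine \cite[Chapter 15]{Geo}. Suppose $f(\mu)<\infty$. Since $\pi_v$ has exponential tails, the increments are then integrable and hence have finite Shannon entropy. Consequently
\begin{equation}\label{eq:energy}
f(\mu)=-\sum_{v\in\cR}\E\log\pi_v\bigl(\phi(v)-\phi(0)\bigr)-\ent(\mu),
\end{equation}
with all terms finite. The \emph{slope} of $\mu$ is the vector $u$ with $\E[\phi(x)-\phi(0)]=u\cdot x$. The \emph{surface tension} $\sigma(u)$ is the infimum of $f$ over stationary laws of slope $u$.

\begin{definition}
A \emph{minimal phase} is an ergodic law $\mu$ on $\Omega$ with slope $u\in\cU$ and $f(\mu)=\sigma(u)<\infty$.
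\end{definition}

Minimal phases are Gibbs; this also follows from Lemma \ref{lem:gibbs} below. Under a minimal phase, almost surely,
\begin{equation}\label{eq:lln}
\lim_{n\to\infty}n^{-1}\bigl(\phi(x+nz)-\phi(x)\bigr)=u\cdot z\qquad\text{for all }x,z\in\Z^d.
\end{equation}
The limit exists by Birkhoff's theorem. It does not depend on $x$, because $\phi(x+nz)-\phi(nz)$ has the same law for all $n$. Hence it is invariant and equals its mean.

The next theorem is needed only to apply our results to particular models.

\begin{theorem}[{\cite[Chapters 6, 8 and 9]{She}}]\label{thm:She}
Let $\cR=\{e_1,\dots,e_d\}$.
\begin{enumerate}
\item The surface tension is strictly convex on $\cU$, and each $u\in\cU$ is the slope of a minimal phase.
\item If $d=2$, this phase is unique and has a trivial tail $\sigma$-algebra.
\item Suppose that the $V_v$ are equal, finite and even, or that they all have bounded domains. Then every ergodic Gibbs law on $\Omega$ with finite free energy and slope in $\cU$ is a minimal phase. This remains true after adding bounded finite-range gradient interactions.
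\end{enumerate}
\end{theorem}

Part (c) covers all the models in Example \ref{ex:models}.

\subsection{Localization and the height offset}
Call $F:\Z^d\to\R$ \emph{anchored} if $|\Lambda_n|^{-1}\sum_{x\in\Lambda_n}\delta_{F(x)}$ converges weakly to a probability measure, and let $\med F$ be the smallest median of the limit. Shifting $F$ or changing it on a finite set does not affect $\med F$. By the ergodic theorem, a stationary real-valued field is almost surely anchored.

\begin{definition}
A minimal phase of slope $u$ is \emph{localized} if the variables $\phi(x)-\phi(0)-u\cdot x$, $x\in\Z^d$, form a tight family. Otherwise it is \emph{delocalized}.
\end{definition}

A tight real-valued cocycle over an ergodic probability-preserving action is a coboundary \cite{MS}. Thus, in a localized phase, $\phi(x)-\phi(0)-u\cdot x=G(T_x\phi)-G(\phi)$ for a measurable $G:\Omega\to\R$. In particular $x\mapsto\phi(x)-u\cdot x$ is almost surely anchored. Denote its median by $h(\phi)$. Then $h(\phi+c)=h(\phi)+c$ and $h(T_z\phi)=h(\phi)+u\cdot z$. The field $\phi(x)-u\cdot x-h(\phi)$ is stationary, and the \emph{height offset} $\theta(\phi)=h(\phi)\bmod 1$ is a function on $\Omega$ with
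\begin{equation}\label{eq:rot}
\theta(T_z\phi)=\theta(\phi)+u\cdot z\pmod 1.
\end{equation}
Height offsets were introduced in \cite[Chapter 8]{She}. The following criterion is proved in Appendix \ref{app:tech}.

\begin{lemma}\label{lem:loc}
Let $\phi,\phi'$ be independent samples of a minimal phase $\mu$. If $\phi-\phi'$ is anchored with positive probability, then $\mu$ is localized.
\end{lemma}

\subsection{Factors of i.i.d.\ fields and F\o lner independence}
Let $U=(U_x)_{x\in\Z^d}$ be i.i.d.\ uniform on $[0,1]$. A stationary law is a \emph{factor of i.i.d.}\ if it is the law of a measurable equivariant function of $U$. By \cite{OW}, this is equivalent to being \emph{Bernoulli}, that is, isomorphic to an i.i.d.\ field.

Let $\mathcal A$ be countable and $\Lambda$ finite. For two laws on $\mathcal A^\Lambda$, let $\dd_\Lambda$ be the minimum over couplings of the expected number of sites at which the two samples differ. This is a jointly convex metric. Optimal couplings can be chosen measurably in a parameter \cite[Corollary 5.22]{Vil}.

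Let $\Z^d$ act on $\R/\Z$ by rotations, possibly trivially, and let $(\theta,Y)$ be a stationary random element of $\R/\Z\times\mathcal A^{\Z^d}$. Say that $Y$ is \emph{F\o lner independent given $\theta$} if
\begin{equation}\label{eq:FI}
\eta_n=|\Lambda_n|^{-1}\,\E\,\dd_{\Lambda_n}\bigl(\Law(Y_{\Lambda_n}\,|\,\theta,Y_{\Lambda_n^c}),\,\Law(Y_{\Lambda_n}\,|\,\theta)\bigr)\longrightarrow0.
\end{equation}
The next lemma is standard for a finite alphabet and constant $\theta$; see \cite{Ada} and \cite[Section 2]{RS}. Appendix \ref{app:code} gives a direct proof of the version stated here.

\begin{lemma}\label{lem:code}
Suppose $Y$ is F\o lner independent given $\theta$, and let $U$ be independent of $\theta$. Then there is a measurable equivariant map $\Psi$ such that $(\theta,\Psi(\theta,U))$ has the law of $(\theta,Y)$.
\end{lemma}

\subsection{Cluster swapping}\label{sec:swap}
We use a discrete form of the construction in \cite[Chapter 8]{She}. For integers $s\equiv w\pmod 2$ let $g_v(s,w)=\pi_v(\frac{s+w}2)\,\pi_v(\frac{s-w}2)$. This is even in $w$ and, by convexity, it decreases to $0$ as $|w|$ grows. Hence
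\[
\wh\pi_v(k,k',w)=\bigl(g_v(k+k',w)-g_v(k+k',w+2)\bigr)\,\one\{w\in|k-k'|+2\Z_+\}
\]
is a probability measure with $(k,k')$-marginal $\pi_v\otimes\pi_v$. It has exponential tails.

A \emph{triple} $\omega=(\phi,\phi',w)$ consists of two height functions and an integer $w_e$ for each edge, such that $X_e=(\nabla_e\phi,\nabla_e\phi',w_e)$ satisfies $\wh\pi_e(X_e)>0$ for all $e$. The \emph{law} of a triple means the law of $X$. We always write
\[
S=\phi+\phi'\qquad\text{and}\qquad D=\phi-\phi'.
\]
Then $|\nabla_eD|\le w_e$. The point of the construction is the following property.
\begin{equation}\label{eq:replace}
\parbox{0.85\textwidth}{If $D^*\equiv D\pmod2$ and $|\nabla_eD^*|\le w_e$ for all $e$, then replacing $D$ by $D^*$, with $S$ and $w$ fixed, gives a triple with the same weights $\wh\pi_e(X_e)$.}
\end{equation}

Let $c\in\Z$. An edge $e=(x,y)$ is \emph{positive at level $c$} if $D(x)+D(y)-2c>w_e$, and \emph{negative at level $c$} if $D(x)+D(y)-2c<-w_e$. Otherwise it is \emph{closed at level $c$}, which is equivalent to
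\begin{equation}\label{eq:closed}
|D(x)-c|+|D(y)-c|\le w_e.
\end{equation}
An edge is closed at no more than $w_e+1$ levels, and it is positive at all sufficiently low levels. The \emph{clusters at level $c$} are the components left after deleting the closed edges. A vertex with $D=c$ is a cluster by itself. Every other cluster is \emph{positive}, with $D>c$ on it, or \emph{negative}, with $D<c$ on it. Positive clusters grow as the level decreases. Thus two positive clusters at any levels are disjoint or nested, and the same holds for negative clusters.

To \emph{swap} a cluster $K$ at level $c$ is to replace $D$ by $2c-D$ on $K$. By \eqref{eq:closed}, this is allowed in \eqref{eq:replace} and it does not change the set of edges closed at level $c$. On $K$ it replaces $(\phi,\phi')$ by $(\phi'+c,\phi-c)$.

A law of triples is \emph{Gibbs} if, for each finite $\Lambda$, it is preserved by resampling $\phi,\phi'$ on $\Lambda$ and $w$ on the edges that meet $\Lambda$, with weights $\prod_{e\text{ meets }\Lambda}\wh\pi_e(X_e)$. The resampled heights have law $\gamma_\Lambda(\,\cdot\,|\,\phi)\otimes\gamma_\Lambda(\,\cdot\,|\,\phi')$. A \emph{finite modification} of $\omega$ is a triple that differs from it at finitely many vertices and edges. The \emph{$\Lambda$-fiber} of $\omega$ is the finite set of triples that share with it $S$, $w$, and the values of $D$ off $\Lambda$. A stationary Gibbs law has these properties.
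\begin{enumerate}[label={\rm(G\arabic*)}]
\item An almost sure property holds almost surely for all finite modifications of $\omega$.
\item The conditional law on each fiber is uniform. Hence a measurable involution that maps each triple to a finite modification with the same $S$ and $w$ preserves the law.
\item Almost surely, no finite modification changes whether a given invariant event occurs.
\end{enumerate}
The first two follow from the definition and \eqref{eq:replace}. The third follows from (G1), because invariant events agree almost surely with tail events \cite[Proposition 14.9]{Geo}.

Define $\wh f$ for stationary laws of triples as in \eqref{eq:f}, with $X_e$ and $\wh\pi_e$ in place of $\nabla_e\phi$ and $\pi_e$. If $\wh f<\infty$, then $X_e$ is integrable and the analogue of \eqref{eq:energy} holds. Relative entropy decreases under projections and is superadditive with respect to product measures. Therefore
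\begin{equation}\label{eq:lower}
\wh f\ge2\sigma(u)\qquad\text{whenever $\phi$ and $\phi'$ both have slope $u$.}
\end{equation}
Call such a law \emph{minimal} if $\wh f=2\sigma(u)<\infty$. The next lemma is the usual easy half of the variational principle. Its proof is in Appendix \ref{app:tech}.

\begin{lemma}\label{lem:gibbs}
A minimal law of triples is Gibbs.
\end{lemma}

\section{Main results}\label{sec:main}

The results of this section are proved in Section \ref{sec:proofs}.

\subsection{The Bernoulli property}
The first theorem treats delocalized phases. It is the main result of the paper.

\begin{theorem}\label{thm:deloc}
Let $\mu$ be a delocalized minimal phase. Then $\mu$ is Bernoulli. More generally, $\mu_q$ is Bernoulli for every $q\ge1$.
\end{theorem}

A localized phase needs one more ingredient, its height offset.

\begin{theorem}\label{thm:loc}
Let $\phi$ be a sample of a localized minimal phase, let $\theta=\theta(\phi)$, and let $U$ be an independent i.i.d.\ uniform field. There is a measurable map $\Psi:\R/\Z\times[0,1]^{\Z^d}\to\Omega$, equivariant for the rotation \eqref{eq:rot} and the shifts, such that $(\theta,\Psi(\theta,U))$ has the law of $(\theta,\phi)$.
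\end{theorem}

Together these give a complete criterion.

\begin{theorem}\label{thm:char}
For a minimal phase $\mu$ of slope $u$, the following are equivalent.
\begin{enumerate}
\item $\mu$ is Bernoulli.
\item $\mu$ is weakly mixing.
\item $\mu$ is delocalized or $u\in\Z^d$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:rational}
If $\mu$ is localized and $u$ is rational, then $\theta$ is uniform on a finite orbit of \eqref{eq:rot}. By Theorem \ref{thm:loc}, $\mu$ is then the average of finitely many translates of a law that is Bernoulli under the finite-index subgroup $\{z:u\cdot z\in\Z\}$.
\end{remark}

\begin{remark}
The rotation in Theorem \ref{thm:loc} cannot be dropped. Localized phases with non-integer slopes, including irrational ones, exist in every dimension $d\ge3$ \cite{AGP}.
\end{remark}

\subsection{Particular models}
The following consequences do not require knowing whether a given phase is localized.

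\begin{corollary}\label{cor:models}
Every minimal phase of a nearest-neighbor model on $\Z^2$ is Bernoulli. Moreover, an ergodic Gibbs law $\mu$ on $\Omega$ with finite free energy and slope $u\in\cU$ is Bernoulli in each of these cases.
\begin{enumerate}
\item The model is one of those in Example \ref{ex:models}\textup{(a)}, at any temperature, and $d=2$.
\item The model is one of those in Example \ref{ex:models}\textup{(a)}, at any temperature, and $u\in\Z^d$.
\item The model is the six-vertex model with $a,b\le c$, and $\mu$ is weakly mixing.
\end{enumerate}
\end{corollary}

The last result extends the picture for $3$-colorings, known for $d=2$ \cite{RS} and for large $d$ \cite{FeS}, to all dimensions.

\begin{corollary}\label{cor:color}
Let $d\ge2$ and let $m$ be an ergodic measure of maximal entropy for proper $3$-colorings of $\Z^d$. Then either $m$ is Bernoulli, or $m$ is the average of two translates of a law that is Bernoulli under the even sublattice.
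\end{corollary}

\section{Absence of infinite clusters}\label{sec:clusters}

From now on $\mu$ is a minimal phase of slope $u$. We attach to it a stationary law $\nu$ of triples. If $\mu$ is delocalized, $\phi$ and $\phi'$ are independent samples of $\mu$. If $\mu$ is localized, they are samples of $\mu$ that have the same offset $\theta$ and are conditionally independent given $\theta$. Given $\phi$ and $\phi'$, the $w_e$ are independent with the conditional laws determined by $\wh\pi_e$.

In both cases $\ent(\phi,\phi')=2\ent(\mu)$. In the localized case this is the Abramov--Rokhlin formula \cite{WZ}, since a rotation has zero entropy. The $w_e$ contribute no relative entropy, so $\wh f(\nu)=2f(\mu)$. Thus $\nu$ is minimal, and it is Gibbs by Lemma \ref{lem:gibbs}. If we condition $\nu$ on an invariant event of positive probability, then both marginals remain $\mu$ by ergodicity, and the law remains minimal by \eqref{eq:lower} and the affinity of $\wh f$.

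In the localized case we fix the additive constants by $h(\phi)=h(\phi')\in[0,1)$. Then $D$ is stationary. This normalization is unaffected by finite modifications, so (G1)--(G3) apply to the normalized heights. The goal of this section is the following result.

\begin{proposition}\label{prop:finite}
The following hold $\nu$-almost surely.
\begin{enumerate}
\item If $\mu$ is delocalized, all clusters at all levels are finite.
\item If $\mu$ is localized, all clusters at level $0$ are finite.
\end{enumerate}
\end{proposition}

We first study Gibbs laws under which $D$ is anchored. Then we show that infinite clusters allow $D$ to be folded into a stationary field at no cost in free energy, so that the first step applies to the folded triple.

\subsection{Anchored pairs}
The first lemma is a form of insertion tolerance that respects hard constraints.

\begin{lemma}\label{lem:raise}
Let $\omega$ be a triple in which $\phi$ satisfies \eqref{eq:lln}. Let $c\in\Z$ and let $B$ be finite. There is a finite modification of $\omega$ in which the edges inside $B$, and the edges that are positive at level $c$ in $\omega$, are all positive at level $c$.
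\end{lemma}

\begin{proof}
Put $a_{-v}=-b_v$ for $v\in\cR$. For $z\in\cR\cup(-\cR)$, define the \emph{slack} of the step from $x$ to $x+z$ as $\phi(x+z)-\phi(x)-a_z$, which may be $+\infty$. An integer-valued function is a height function exactly when all its slacks are nonnegative. Let $\ell(y)$ be the least total slack of a path from $B$ to $y$, and for an integer $m\ge1$ let
\[
\psi=\phi+(m-\ell)^+.
\]
Since $\ell$ increases along a step by at most the slack, $\psi$ is a height function. Also $\psi\ge\phi$, and $\psi=\phi+m$ on $B$.

We check that $\{\ell<m\}$ is finite. Consider a path from $x\in B$ with total slack below $m$ that uses the step $z$ exactly $n\ge1$ times. Reordering its steps does not change its total slack. Moving the $z$-steps to the front gives $\phi(x+nz)-\phi(x)-na_z<m$. Since $u\cdot z>a_z$, \eqref{eq:lln} bounds $n$. So these paths have bounded length.

It remains to choose $w$. For an edge $e=(x,y)$ with $D(x),D(y)>c$, put
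\[
\alpha=\phi'(y)-\phi(x)+c\qquad\text{and}\qquad\beta=\phi(y)-\phi'(x)-c.
\]
Then $\alpha+\beta=\nabla_eS$ and $\beta-\alpha=D(x)+D(y)-2c$, and $\nabla_e\phi$ and $\nabla_e\phi'$ lie strictly between $\alpha$ and $\beta$. The values of $w_e$ that make $e$ positive at level $c$ have total weight
\[
\pi_e(\nabla_e\phi)\,\pi_e(\nabla_e\phi')-\pi_e(\alpha)\,\pi_e(\beta).
\]
By convexity, this vanishes if and only if $V_e$ is finite and affine on $[\alpha,\beta]$. Replacing $\phi$ by $\psi$ enlarges this interval, so an edge that was positive can be kept positive. For an edge inside $B$, both endpoints of the interval move outward by $m$. Since $V_e$ is not finite and affine on all of $\Z$, these edges can be made positive when $m$ is large. Only edges that meet $\{\ell<m\}$ need new values of $w$.
\end{proof}

\begin{lemma}\label{lem:anchored}
Consider a stationary Gibbs law of triples under which, almost surely, $D$ is anchored and both $\phi$ and $\phi'$ satisfy \eqref{eq:lln}. Then the following hold almost surely.
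\begin{enumerate}
\item At each level there is at most one infinite positive cluster and at most one infinite negative cluster.
\item There is at most one level with no infinite cluster.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize so that $\med D=0$. Then $D$ is stationary, and the normalization is unaffected by finite modifications.

(a) Fix $c$ and let $N$ be the number of infinite positive clusters at level $c$. Suppose $N\ge2$, and apply Lemma \ref{lem:raise} to a cube that meets $\min(N,3)$ of them. The modification adds finitely many positive edges, removes none, and joins these clusters. If $N=2$, it changes the invariant variable $N$ to $1$. By (G3), this case has probability zero. If $N\ge3$, it creates a cluster with at least three ends. In a stationary finite-range bond percolation on $\Z^d$, almost surely no cluster has more than two ends \cite{BK,BLPS}. By (G1), this case also has probability zero. For negative clusters exchange $\phi$ and $\phi'$.

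(b) Let $A$ be the event that there is no infinite cluster at either of two given levels $c\ne c'$. On $A$, swapping the cluster of the origin at level $c$ is an involution of $A$. By (G2), the finite measure $\P(A,\,D(0)\in\cdot\,)$ is symmetric about $c$. It is also symmetric about $c'$. Hence it is periodic, and so it is zero.
\end{proof}

\subsection{Folding}
A \emph{layering} of a triple is a function $k:\Z^d\to\Z$ such that, for every $j$, the set $\{k\ge j\}$ is either $\Z^d$ or a possibly empty union of infinite positive clusters at level $j$. Let $\bar\jmath\in\{0,1\}$ be the parity of $j$, and put
\[
\iota_j(t)=\begin{cases}t-j,&j\text{ even},\\ j+1-t,&j\text{ odd}.\end{cases}
\]
This isometry of $\Z$ preserves parity and maps $\{j,j+1\}$ onto $\{0,1\}$. The \emph{fold} of $D$ along $k$ is
\[
\wt D(x)=\iota_{k(x)}(D(x)).
\]
It does not change if the same even integer is added to $D$ and $k$.

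\begin{lemma}\label{lem:fold}
Let $k$ be a layering of a triple $\omega$.
\begin{enumerate}
\item Replacing $D$ by $\wt D$, with $S$ and $w$ fixed, gives a triple $\wt\omega$. In $\wt\omega$, each edge with exactly one endpoint in $\{k\ge j\}$ is closed at level $\bar\jmath$. Also $|\nabla_ek|\le w_e$ for all $e$.
\item Let $n>r$ and $\partial=\Lambda_n\setminus\Lambda_{n-r}$. The values of $D$ on $\Lambda_n$ are determined by those of $\wt D$ on $\Lambda_n$, those of $w$ inside $\Lambda_n$, those of $k$ on $\partial$, and $j_0=\min_{\Lambda_n}k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $k$ has the same value at both ends of $e$, then $|\nabla_e\wt D|=|\nabla_eD|\le w_e$. Otherwise label the ends $x,y$ so that $a=k(y)+1\le b=k(x)$, and take $j\in[a,b]$. By the definition of a layering, $D(x)>b$ and $e$ is closed at level $a$ in $\omega$. Since $|\wt D(x)-\bar b|=D(x)-b$ and $|\wt D(y)-\bar a|=|D(y)-a|$, the triangle inequality gives
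\[
|\wt D(x)-\bar\jmath|\le D(x)-j\qquad\text{and}\qquad|\wt D(y)-\bar\jmath|\le|D(y)-a|+j-a.
\]
Therefore
\begin{equation}\label{eq:fold}
|\wt D(x)-\bar\jmath|+|\wt D(y)-\bar\jmath|\le D(x)-j+|\wt D(y)-\bar\jmath|\le D(x)-a+|D(y)-a|\le w_e.
\end{equation}
So $|\nabla_e\wt D|\le w_e$, \eqref{eq:replace} applies, and $e$ is closed at level $\bar\jmath$ in $\wt\omega$. Moreover $k(x)-k(y)\le D(x)-a\le w_e$.

(b) Let $J_j=\{k\ge j\}\cap\Lambda_n$, so that $J_{j_0}=\Lambda_n$. For $j>j_0$, each point of $J_j$ lies in an infinite positive cluster at level $j$ that is contained in $\{k\ge j\}$. Hence it is joined to $J_j\cap\partial$ by a path in $J_j$ of edges that are positive at level $j$. In particular $J_j=\varnothing$ for $j>\max_\partial k$.

We recover the remaining sets by downward induction. Let $j>j_0$ and suppose that the $J_i$ with $i>j$ are known. Then $D$ is known on $J_{j+1}$. Define $D_j=D$ on $J_{j+1}$ and $D_j=\iota_j^{-1}(\wt D)$ on $\Lambda_n\setminus J_{j+1}$. This function is known, and it equals $D$ on $J_j$. For an edge from $x\in J_j$ to $y\in\Lambda_n\setminus J_j$, \eqref{eq:fold} gives
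\[
|D_j(x)-j|+|D_j(y)-j|=D(x)-j+|\wt D(y)-\bar\jmath|\le w_e.
\]
Thus $J_j$ is exactly the set of points that can be reached from $J_j\cap\partial$ along edges $e=(x,y)$ inside $\Lambda_n$ with $D_j(x)+D_j(y)-2j>w_e$. This determines $k$, and hence $D$, on $\Lambda_n$.
\end{proof}

\begin{lemma}\label{lem:foldmin}
Let $\omega$ have a minimal law with both marginals equal to $\mu$. Let $k$ be a random layering such that $(X,\,D-k,\,k\bmod2)$ is stationary. Then the law of $\wt\omega$ satisfies the hypotheses of Lemma \ref{lem:anchored}.
\end{lemma}

\begin{proof}
The value $\wt D(x)$ is a function of $D(x)-k(x)$ and the parity of $k(x)$. So $(\wt X,\wt D)$ is stationary and $\wt D$ is anchored. The increments of $\wt D$ are bounded by $w$ and hence are integrable. By Birkhoff's theorem $n^{-1}(\wt D(x+nz)-\wt D(x))$ converges almost surely and in $L^1$, and by stationarity the limit is $0$. Thus both surfaces $(S\pm\wt D)/2$ have slope $u$ and satisfy \eqref{eq:lln}.

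It remains to prove that the law is Gibbs. By \eqref{eq:replace}, $\wh\pi_e(\wt X_e)=\wh\pi_e(X_e)$. In view of \eqref{eq:energy}, \eqref{eq:lower} and Lemma \ref{lem:gibbs}, it suffices to show that $\ent(\wt X)\ge\ent(X)$.

Let $X^n$ and $\wt X^n$ be the restrictions to the edges inside $\Lambda_n$. We may assume $k(0)\in\{0,1\}$. Let $G_n$ be the event that $|\wt D(0)|$ and $\max_{\Lambda_n}|k|$ are at most $n^{d+1}$. Since $|\nabla_ek|\le w_e$, Markov's inequality gives $\P(G_n)\to1$. By Lemma \ref{lem:fold}(b), given $\wt X^n$, there are at most $\exp(O(n^{d-1}\log n))$ possible values of $X^n$ on $G_n$. In any case there are at most $\prod_e(w_e+1)$ of them. Hence
\[
H(X^n\,|\,\wt X^n)\le\log2+O(n^{d-1}\log n)+\sum_{e\text{ inside }\Lambda_n}\E\bigl[\one_{G_n^c}\log(w_e+1)\bigr]=o(n^d),
\]
by uniform integrability. This gives the entropy inequality.
\end{proof}

\subsection{Finiteness of the clusters}
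Let $I_j$ be the union of the infinite positive clusters at level $j$. Since $\nu$ is symmetric in $\phi$ and $\phi'$, it is enough to rule out infinite positive clusters.

\begin{proof}[Proof of Proposition \ref{prop:finite}\textup{(a)}]
Suppose that the invariant event that some $I_j$ is nonempty has positive probability, and condition on it. Take $\phi'(0)=0$ and let $\phi(0)$ be an independent fair bit. Then $(X,D\bmod2)$ is stationary. The sets $I_j\subset\{D>j\}$ decrease in $j$. They cover $\Z^d$, because every finite path is positive at all sufficiently low levels. Hence
\[
k(x)=\max\{j:x\in I_j\}
\]
is a layering, and $D-k$ is an equivariant function of $X$. So Lemmas \ref{lem:foldmin} and \ref{lem:anchored} apply to $\wt\omega$.

It follows that the total number of infinite clusters of $\wt\omega$ at levels $0$ and $1$ is at least one and at most four. By Lemma \ref{lem:fold}(a), a cluster of $\wt\omega$ at level $i\in\{0,1\}$ cannot cross the boundary of $\{k\ge j\}$ when $\bar\jmath=i$. So $k$ takes at most two values on it. The maximum $k^*$ of $k$ over these infinite clusters is therefore finite. Now $D-k^*$ is an equivariant function of $(X,D\bmod2)$, so it is stationary and $D$ is anchored. By Lemma \ref{lem:loc}, $\mu$ is localized, contrary to assumption.
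\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}\textup{(b)}]
Use the layering that equals $0$ on $I_0$ and $-1$ elsewhere. Then $\wt D=D$ on $I_0$ and $\wt D=-D$ elsewhere. The triples $\omega$ and $\wt\omega$ have the same clusters at level $0$, and all the infinite ones are positive in $\wt\omega$. By Lemmas \ref{lem:foldmin} and \ref{lem:anchored}, there is at most one of them.

Let $A=\{I_0\ne\varnothing\}$ and suppose $\P(A)>0$. Put
\[
\Delta=\arctan\bigl(\phi(0)-h(\phi)\bigr)-\arctan\bigl(\phi'(0)-h(\phi')\bigr).
\]
Conditionally on the invariant event $A$, both surfaces have law $\mu$. So $\E[\Delta\one_A]=0$. On $A\cap\{0\notin I_0\}$ the cluster of the origin at level $0$ is finite. Swapping it preserves this event and changes the sign of $\Delta$. By (G2), this event contributes zero to the expectation, and hence $\E[\Delta\one\{0\in I_0\}]=0$. But $\Delta>0$ when $0\in I_0$, and $\P(0\in I_0)>0$ by stationarity. This is a contradiction.
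\end{proof}

\section{F\o lner independence and the Bernoulli property}\label{sec:FI}

If $\mu$ is localized, let $q=1$ and keep the normalization of Section \ref{sec:clusters}. If $\mu$ is delocalized, fix any $q\ge1$ and enlarge $\nu$ so that $\phi$ and $\phi'$ are independent samples of $\mu_q$. The enlarged law is again stationary and Gibbs. Encode $\phi\in\Omega_q$ by the field
\[
Y^\phi(x)=\bigl(\phi(x)\bmod q,\ (\phi(x+e_i)-\phi(x))_{i\le d}\bigr).
\]
For finite $B$, let $\delta_B(\phi,\phi')\in[0,|B|]$ be the $\dd_B$-distance between the laws of $Y_B$ under $\gamma_B(\,\cdot\,|\,\phi)$ and $\gamma_B(\,\cdot\,|\,\phi')$. It depends only on the heights in $B^+=B+\Lambda_r$, and it vanishes if $\phi-\phi'$ equals a constant multiple of $q$ on $B^+$. Set
\[
\eps_n=|\Lambda_n|^{-1}\,\E\,\delta_{\Lambda_n}(\phi,\phi').
\]

\begin{proposition}\label{prop:eps}
$\eps_n\to0$ as $n\to\infty$.
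\end{proposition}

Both cases use the same way of producing couplings. Suppose $(\psi,\psi',w)$ is obtained from $\omega$ by a possibly random operation that preserves the uniform law on each $\Lambda$-fiber. By (G2),
\begin{equation}\label{eq:couple}
\text{given the heights off $\Lambda$, the pair $(\psi,\phi')$ is a coupling of $\gamma_\Lambda(\,\cdot\,|\,\phi)$ and $\gamma_\Lambda(\,\cdot\,|\,\phi')$.}
\end{equation}

\subsection{Localized phases}

\begin{proof}[Proof of Proposition \ref{prop:eps} for localized $\mu$]
Swap all clusters at level $0$ that are contained in $\Lambda_n$. This is an involution of each $\Lambda_n$-fiber. It gives $\psi(x)=\phi'(x)$ whenever the cluster $C(x)$ of $x$ is contained in $\Lambda_n$. By \eqref{eq:couple},
\[
\eps_n\le\frac{d+1}{|\Lambda_n|}\sum_{x\in\Lambda_{n+1}}\P\bigl(C(x)\not\subset\Lambda_n\bigr).
\]
This tends to zero by stationarity and Proposition \ref{prop:finite}(b).
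\end{proof}

\subsection{Swapping rates}
Let $\mu$ be delocalized. By Proposition \ref{prop:finite}(a) all clusters are finite, and this persists under finite modifications. Only levels in $q\Z$ are used below. This set of levels does not depend on the choice of representatives in $\Omega_q$.

Fix $M\ge2$. Let $c^+(x)$ be the largest level $c\in q\Z$ at which $x$ lies in a positive cluster with at least $M$ vertices, and let $K^+(x)$ be that cluster. Such levels exist and are smaller than $D(x)$. Define $c^-(x)$ and $K^-(x)$ in the same way, with the smallest level and negative clusters. Let $\Phi_x^\pm$ be the operation of swapping $K^\pm(x)$ at level $c^\pm(x)$.

\begin{lemma}\label{lem:inverse}
In the triple $\Phi_x^+\omega$, the pair $(K^-(x),c^-(x))$ equals the pair $(K^+(x),c^+(x))$ of $\omega$. The same holds with the signs exchanged. In particular, $\Phi_x^+$ and $\Phi_x^-$ are inverse to each other.
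\end{lemma}

\begin{proof}
Write $K=K^+(x)$ and $c=c^+(x)$. After the swap, $K$ is a negative cluster at level $c$. For $j>0$, the negative clusters at level $c-j$ that meet $K$ are contained in $K$. They are exactly the former positive clusters at level $c+j$ contained in $K$. If $j\in q\Z$, none of those containing $x$ has $M$ or more vertices.
\end{proof}

We will apply $\Phi_x^\pm$ at rate $1/|K^\pm(x)|$. The total rate of the swaps that involve a site $y$ is then $\lambda(y)=\lambda^+(y)+\lambda^-(y)$, where
\[
\lambda^\pm(y)=\sum_{x\in\Z^d}\frac{\one\{y\in K^\pm(x)\}}{|K^\pm(x)|}.
\]
A given cluster at a given level is swapped at total rate at most $1$, because $x\in K^\pm(x)$.

Fix a cube $B=\Lambda_L$. A set \emph{cuts} $B^+$ if it contains some but not all points of $B^+$. Let $\kappa$ be the number of pairs $(K,c)$ such that $K$ is a cluster at level $c$, $|K|\ge M$, and $K$ cuts $B^+$. The essential feature of the next lemma is that the bound in (a) does not depend on $M$.

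\begin{lemma}\label{lem:rates}
The rates have the following properties.
\begin{enumerate}
\item $\E[\lambda(0)^2]\le8$ for every $M$.
\item $\E\kappa\to0$ as $M\to\infty$.
\item $\E[\xi\lambda(0)]\to2\E\xi$ as $M\to\infty$, for every bounded random variable $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Abbreviate $K_x=K^+(x)$. Positive clusters that share a point are nested. Hence
\[
\lambda^+(y)^2\le2\sum_xF(x,y),\qquad\text{where}\quad F(x,y)=\frac1{|K_x|}\sum_{x':\,K_{x'}\subset K_x}\frac{\one\{y\in K_{x'}\}}{|K_{x'}|}.
\]
Each $x'$ in the last sum belongs to $K_x$, so $\sum_yF(x,y)\le1$. Mass transport gives $\E[\lambda^+(0)^2]\le2$. The same bound holds for $\lambda^-$, and (a) follows.

(b) If a cluster at level $c$ cuts $B^+$, it contains an endpoint of an edge inside $B^+$ that is closed at level $c$. So, even without the restriction on size, there are at most $2\sum_{e\text{ inside }B^+}(w_e+1)$ such pairs $(K,c)$. This bound is integrable. All these clusters are finite, so $\kappa=0$ for large $M$. Dominated convergence applies.

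(c) By (a), the variables $\lambda(0)$ have weak limit points in $L^2$ as $M\to\infty$. Since $|\lambda(e_i)-\lambda(0)|\le\kappa$, (b) shows that every limit point is invariant. Mass transport gives $\E[\lambda(0)\one_A]=2\P(A)$ for every invariant event $A$. So the only limit point is the constant $2$.
\end{proof}

\subsection{Delocalized phases}
Coupling the two surfaces separately in translates of $B$ costs about $\eps_L$ per site. We first run the swaps for a short time. In a block that has been swapped exactly once, $\psi$ agrees with $\phi'$ up to a constant, and the cost of that block is saved.

\begin{proof}[Proof of Proposition \ref{prop:eps} for delocalized $\mu$]
Fix $L$, $M$ and $t\ge0$, and let $\Lambda=\Lambda_n$. Put $\xi_y=\delta_{y+B}(\phi,\phi')/|B|\in[0,1]$, so that $\E\xi_y=\eps_L$.

Run a Markov chain $(\omega_s)_{0\le s\le t}$ on the $\Lambda$-fiber of $\omega_0=\omega$. For each $x$ and each sign such that currently $K^\pm(x)\subset\Lambda$, the chain applies $\Phi_x^\pm$ at rate $1/|K^\pm(x)|$. By Lemma \ref{lem:inverse}, every move has a reverse move with the same cluster and the same rate. So the chain is reversible for the uniform law on the fiber, and every $\omega_s$ has the law of $\omega$. Write $\omega_t=(\psi,\psi',w)$.

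Take a maximal grid of disjoint translates $y+B^+$ inside $\Lambda$. Resample $(\psi,\phi')$ in each of the cubes $y+B$, independently, by a coupling that attains $\delta_{y+B}(\psi,\phi')$. This preserves the marginals in \eqref{eq:couple}. Hence
\begin{equation}\label{eq:tiles}
\eps_n\le\frac1{|\Lambda|}\sum_y\E\,\delta_{y+B}(\psi,\phi')+1-\frac{|B|}{|B^+|}+o(1)\qquad\text{as }n\to\infty.
\end{equation}

Fix one of the grid points $y$. Let $\lambda_\Lambda(y)\le\lambda(y)$ be the part of $\lambda(y)$ that comes from clusters contained in $\Lambda$. Let $N$ be the number of moves during $[0,t]$ whose cluster contains $y$. Let $G\le N$ be the sum of $\xi_y(\omega_{s-})$ over the times $s$ of these moves. Let $Q$ be the event that the cluster of some move cuts $y+B^+$. We claim that
\begin{equation}\label{eq:gain}
|B|^{-1}\delta_{y+B}(\psi,\phi')\le\xi_y(\omega_0)-G+2N(N-1)+2\cdot\one_Q.
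\end{equation}
If $Q$ occurs or $N\ge2$, the right-hand side is at least $1$. If $Q$ fails and $N=0$, then $\psi=\phi$ on $y+B^+$, and the two sides are equal. If $Q$ fails and $N=1$, then exactly one move touches $y+B^+$, and its cluster contains all of $y+B^+$. In that case $G=\xi_y(\omega_0)$, and $\psi=\phi'+c$ on $y+B^+$ for some $c\in q\Z$. So both sides are zero. This proves \eqref{eq:gain}.

Since the chain is stationary in time,
\[
\E G=t\,\E[\xi_y\lambda_\Lambda(y)]\qquad\text{and}\qquad\P(Q)\le t\,\E\kappa.
\]
Let $P_s$ be the semigroup of the chain, which is a contraction on $L^2$. The total rate of the moves counted by $N$ that enter a state equals the total rate $\lambda_\Lambda(y)$ of those that leave it. Summing over ordered pairs of such moves gives
\[
\E[N(N-1)]=2\iint_{0<s<s'<t}\E\bigl[\lambda_\Lambda(y)\,P_{s'-s}\lambda_\Lambda(y)\bigr]\,ds\,ds'\le t^2\,\E[\lambda(y)^2]\le8t^2,
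\]
by Lemma \ref{lem:rates}(a). All clusters are finite, so $\E[\xi_y\lambda_\Lambda(y)]\to\E[\xi_0\lambda(0)]$ as the distance from $y$ to $\Lambda^c$ tends to infinity. Now \eqref{eq:tiles} and \eqref{eq:gain} yield
\[
\limsup_{n\to\infty}\eps_n\le\eps_L-t\,\E[\xi_0\lambda(0)]+16t^2+2t\,\E\kappa+1-\frac{|B|}{|B^+|}.
\]
Let $M\to\infty$ using Lemma \ref{lem:rates}(b) and (c), and choose $t=\eps_L/16$. We obtain
\[
\limsup_{n\to\infty}\eps_n\le\eps_L-\frac{\eps_L^2}{16}+1-\frac{|\Lambda_L|}{|\Lambda_{L+r}|}.
\]
Finally let $L\to\infty$ along a sequence on which $\eps_L\to\eps=\liminf_n\eps_n$. Then $\eps\le\limsup_n\eps_n\le\eps-\eps^2/16$. Hence $\eps=0$ and $\eps_n\to0$.
\end{proof}

\subsection{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorems \ref{thm:deloc} and \ref{thm:loc}]
In the delocalized case set $\theta=0$, with the trivial action. In both cases $\phi$ and $\phi'$ are conditionally i.i.d.\ given $\theta$, and $\theta$ is determined by either surface off any finite set. Let $Y=Y^\phi$. Given $\phi$ off $\Lambda_n$, the law of $Y_{\Lambda_n}$ is its law under $\gamma_{\Lambda_n}(\,\cdot\,|\,\phi)$. Averaging its law under $\gamma_{\Lambda_n}(\,\cdot\,|\,\phi')$ over $\phi'$, given $\theta$, gives $\Law(Y_{\Lambda_n}\,|\,\theta)$. The values of $Y$ off $\Lambda_{n+1}$ are determined by $\phi$ off $\Lambda_n$. By the convexity of $\dd_{\Lambda_n}$, the quantity in \eqref{eq:FI} therefore satisfies
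\[
|\Lambda_{n+1}|\,\eta_{n+1}\le|\Lambda_n|\,\eps_n+|\Lambda_{n+1}\setminus\Lambda_n|.
\]
Proposition \ref{prop:eps} shows that $Y$ is F\o lner independent given $\theta$. Both theorems follow from Lemma \ref{lem:code}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Bernoulli shifts are weakly mixing. If $\mu$ is localized and $u\notin\Z^d$, then \eqref{eq:rot} makes $e^{2\pi i\theta}$ a nonconstant eigenfunction. So (b) implies (c). If $\mu$ is localized and $u\in\Z^d$, then $\theta$ is invariant and hence constant. So (c) implies (a), by Theorems \ref{thm:deloc} and \ref{thm:loc}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:models}]
Tail triviality implies mixing, so the first claim follows from Theorems \ref{thm:She}(b) and \ref{thm:char}. In cases (a)--(c), $\mu$ is a minimal phase by Theorem \ref{thm:She}(c). Case (a) is then part of the first claim, and (b) and (c) follow from Theorem \ref{thm:char}.
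\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:color}]
Regard $m$ as a law on $\Omega_3$, as in Example \ref{ex:models}(c), and let $\mu$ be its projection to $\Omega$. Projection preserves entropy, every stationary law on $\Omega$ lifts to $\Omega_3$, and $f=d\log2-\ent$. So $\mu$ minimizes $f$ among all stationary laws.

The maximal entropy is positive, since one may give color $0$ to the even sites and color the odd sites freely with $1$ and $2$. If $u_i\in\{1,2\}$ for some $i$, then the increments in direction $e_i$ are constant, so $T_{e_i}$ acts trivially and the entropy is zero. Hence $u\in\cU=(1,2)^d$ and $\mu$ is a minimal phase. The map $\phi(x)\mapsto3\sum_ix_i-\phi(x)$ preserves $f$. By the strict convexity in Theorem \ref{thm:She}(a), $u=(\frac32,\dots,\frac32)$.

The law $\mu_3$ is the average of the three color rotations of $m$, so $m\ll\mu_3$. If $\mu$ is delocalized, then $\mu_3$ is Bernoulli, hence ergodic, and $m=\mu_3$.

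If $\mu$ is localized, then $h(\phi)\bmod3$ is a function of the coloring, and $T_z$ adds $\frac32\sum_iz_i$ to it. By ergodicity it takes two values under $m$, and they differ by $\frac32$. These values are distinct modulo $1$. So $h(\phi)\bmod3$, and with it the coloring, is $m$-almost surely determined by the increments. Thus $m$ is isomorphic to $\mu$, and Remark \ref{rem:rational} gives the second alternative.
\end{proof}

\appendix
\section{Technical lemmas}\label{app:tech}

\subsection{Minimal laws are Gibbs}
\begin{proof}[Proof of Lemma \ref{lem:gibbs}]
Let $\rho$ be minimal. Let $B=\Lambda_L$, let $F$ be the set of edges that meet $B$, and take $m\ge L+2r$. The Gibbs kernel $\wh\gamma$ for $X_F$ is $\bigotimes_{e\in F}\wh\pi_e$ conditioned on the event that the new increments, together with the remaining ones, are gradients. Since $d\ge2$, the shell $\Lambda_{L+r}\setminus B$ is connected. So $\wh\gamma$ depends only on $X_{F'}$, where $F'$ is the set of edges based in $\Lambda_m$ that are not in $F$. Put
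\[
\delta=\E\,\cH\bigl(\Law(X_F\,|\,X_{F'})\,\big\|\,\wh\gamma\bigr).
\]
It suffices to show that $\delta=0$ for all $L$ and $m$, and then to let $m\to\infty$.

Tile $\Z^d$ periodically by translates of $\Lambda_m$. Let $\rho'$ be obtained from $\rho$ by resampling with the Gibbs kernel in the copy of $B$ in each tile, independently. Restrict all laws to the edges based in a cube made of $N$ tiles, and let $\Pi$ be the product of the $\wh\pi_e$ over these edges. The laws $\rho$ and $\rho'$ agree on the edges that were not resampled. On the support of $\rho'$, its density with respect to $\Pi$ depends only on those edges. Therefore
\[
\cH(\rho\,\|\,\Pi)-\cH(\rho'\,\|\,\Pi)=\cH(\rho\,\|\,\rho')\ge N\delta.
\]
For the inequality, condition on the edges that were not resampled, use superadditivity with respect to the product of the $N$ kernels, and then use convexity to drop the conditioning outside each tile.

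Let $\rho''$ be the average of the shifts of $\rho'$ over a period. By convexity, $\wh f(\rho'')\le\wh f(\rho)-\delta/|\Lambda_m|$. In particular $\rho''$ has integrable increments. Height differences between corners of tiles were not changed, so both of its slopes equal $u$. Now \eqref{eq:lower} forces $\delta=0$.
\end{proof}

\subsection{A criterion for localization}
\begin{proof}[Proof of Lemma \ref{lem:loc}]
Normalize $D=\phi-\phi'$ by $D(0)=0$. Let $\tau_t$ be the upper density of $\{x:|D(x)|>t\}$ along the cubes $\Lambda_n$. The event $A=\{\tau_t\to0\text{ as }t\to\infty\}$ has positive probability by assumption. It is unaffected by adding to $D$ a constant or an anchored function. The field $T_z\phi-\phi$ is stationary and hence anchored. So, up to null sets, $A$ is invariant under shifts of $\phi$ alone, and also under shifts of $\phi'$ alone. By independence and the ergodicity of $\mu$, $\P(A)=1$.

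Stationarity of the increments and Fatou's lemma give
\[
\P(|D(z)|>2t)=\lim_{n\to\infty}\E\Bigl[|\Lambda_n|^{-1}\sum_{x\in\Lambda_n}\one\{|D(x+z)-D(x)|>2t\}\Bigr]\le2\,\E\tau_t.
\]
Thus the variables $D(z)$ are tight. Let $m(z)$ be a median of $\phi(z)-\phi(0)$. The symmetrization inequality
\[
\P\bigl(|\phi(z)-\phi(0)-m(z)|>t\bigr)\le2\,\P(|D(z)|>t)
\]
shows that the centered increments are tight as well. Choose $t$ so that the left-hand side is below $1/3$ for all $z$. Additivity of the increments then gives $|m(z+z')-m(z)-m(z')|\le3t$. Hence $|n^{-1}m(nz)-m(z)|\le3t$ for all $n$. By \eqref{eq:lln}, $n^{-1}m(nz)\to u\cdot z$. So $|m(z)-u\cdot z|\le3t$ for all $z$, and $\mu$ is localized.
\end{proof}

\section{Construction of the factor map}\label{app:code}

\begin{proof}[Proof of Lemma \ref{lem:code}]
Split $U$ into countably many independent i.i.d.\ uniform fields. Choose $n_k$ with $\eta_{n_k}\le2^{-k}$ and $n_k\le2^{-k}n_{k+1}$. By the Rokhlin lemma for free $\Z^d$-actions \cite{OW}, there is a family $\cC_k$ of disjoint translates of $\Lambda_{n_k}$ that is an equivariant function of one of these fields and covers the origin with probability at least $1-2^{-k}$.

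For a cube $C$ put
\[
m_C=\Law(Y_C\,|\,\theta)\qquad\text{and}\qquad\eta(\theta,C)=\E\bigl[\dd_C\bigl(\Law(Y_C\,|\,\theta,Y_{C^c}),\,m_C\bigr)\,\big|\,\theta\bigr].
\]
Let $C_1,\dots,C_l$ be disjoint cubes in $C$. Couple $\Law(Y_{C_i}\,|\,\theta,Y_{C_1},\dots,Y_{C_{i-1}})$ optimally with $m_{C_i}$, for $i=1,\dots,l$ in turn. By convexity, this gives a coupling of $m_C$ and $\bigotimes_im_{C_i}$ with at most $\sum_i\eta(\theta,C_i)$ expected disagreements on $\bigcup_iC_i$. We choose these couplings measurably for cubes $C$ centered at the origin and extend the choice by equivariance.

We now build fields $Y^k$ on $\bigcup\cC_k$ whose law, given $\theta$ and all the families of cubes, is $\bigotimes_{C\in\cC_k}m_C$. Sample $Y^1$ using a fresh uniform variable at the center of each cube. Given $Y^k$ and $C\in\cC_{k+1}$, let $C_1,\dots,C_l$ be the cubes of $\cC_k$ contained in $C$, in lexicographic order. Sample $Y^{k+1}_C$ from the coupling above, conditionally on $(Y^k_{C_i})_{i\le l}$, using a fresh uniform variable at the center of $C$. Different cubes $C$ use disjoint data, so $Y^{k+1}$ has the required law. Each $Y^k$ is an equivariant function of $(\theta,U)$.

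Outside an event of probability $O(2^{-k})$, the origin lies in a cube of $\cC_k$ that is contained in a cube of $\cC_{k+1}$. The cubes are independent of $\theta$, and $\E\,\eta(\theta,C)=\eta_{n_k}|C|$ for each translate $C$ of $\Lambda_{n_k}$. So, by mass transport, the probability that the origin lies in such nested cubes and $Y^{k+1}(0)\ne Y^k(0)$ is at most $\eta_{n_k}$. By the Borel--Cantelli lemma, at each site $Y^k$ is almost surely defined and constant for all large $k$. Call the limit $\Psi(\theta,U)$.

A given finite set $F$ lies in a single cube of $\cC_k$ with probability tending to one. On that event the conditional law of $Y^k_F$ is $\Law(Y_F\,|\,\theta)$. Hence $(\theta,\Psi(\theta,U))$ has the law of $(\theta,Y)$.
\end{proof}

\end{document}
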